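\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}\ }
\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}

\title[Extremals for traces of negative powers]{Extremals for traces of negative powers of conformally covariant operators on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a conformal class of metrics of volume one on a closed connected $n$-manifold, and let $A_g$ be a non-negative conformally covariant operator with leading part $\Delta^{n/2}$ whose null space is the constants. Okikiolu proved that the infimum over $\Gamma$ of the regularized trace of $A_g^{-1}$ is at most the corresponding value for the round sphere, and is attained when it is smaller. We extend this theorem, in every dimension, to $\trace A_g^{-s}$ for all $s>1$, and to all positive combinations of these traces with the regularized one. The minimizers are smooth whenever the regularized trace occurs in the combination. For a pure power they are measures, and an example shows that a smooth minimizer need not exist. The main step is a sharp inequality on the sphere: for every $n$ and every $s>1$, the round metrics are the only minimizers in their conformal class of the zeta function of the critical GJMS operator.
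\end{abstract}

\maketitle

\head{Section 1. Introduction and Results.}
\medskip

Write $\sigma$ for the rotation invariant probability measure on the unit sphere $S^n\subset\R^{n+1}$, and $\square$ for the operator which multiplies spherical harmonics of degree $l$ by $l(l+1)\cdots(l+n-1)$. For even $n$ this is the GJMS operator of order $n$. The following result is due to Carlen and Loss [CL] and Beckner [Be].

\begin{stmt}{Logarithmic Hardy--Littlewood--Sobolev inequality}
Every probability density $F$ on $(S^n,\sigma)$ of finite entropy satisfies
\[
\int F\,\square^{-1}F\,d\sigma\ \le\ \frac2{n!}\int F\log F\,d\sigma .
\]
\end{stmt}

Morpurgo [Mor1] recognized this as a spectral inequality: at fixed volume, the round metric minimizes the regularized trace of $\square^{-1}$ in its conformal class. Okikiolu [Ok1] studied the same minimization in the following setting, which we keep throughout.

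Let $M$ be a closed connected manifold of dimension $n\ge1$, and let $\Gamma$ consist of the metrics of volume one in a conformal class. Fix $g\in\Gamma$, with volume element $dV$. Let $A=A_g$ be \emph{of type $\Delta^{n/2}$}: a real, self-adjoint, non-negative classical pseudodifferential operator with principal symbol $|\xi|_g^n$, whose null space is the constants. For the other metrics of $\Gamma$ put $A_{F^{2/n}g}=F^{-1}A_g$. Negative powers of $A$ are taken to vanish on constants. The kernel of $A^{-1}$ satisfies
\[
G(x,y)=-\frac{2n}{\gamma_n}\log d_g(x,y)+m_g(x)+o(1)\quad\text{as }y\to x,
\qquad \gamma_n=n!\,|S^n| .
\]
The function $m_g$ is the \emph{Robin mass}, and $\trace A_g^{-1}$ means $\int m_g\,dV$. On the round sphere of volume one we use the operator $\square_0=|S^n|\,\square$.

\begin{stmt}{Okikiolu's theorem {\rm[Ok1, Theorem 1]}}
One has $\inf_\Gamma\trace A_g^{-1}\le\trace\square_0^{-1}$. If the inequality is strict, the infimum is attained by a metric in $\Gamma$ of constant Robin mass.
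\end{stmt}

Strict inequality was later proved for the Laplacian on surfaces of positive genus [Ok2]. There is a CR version of the theorem [Ma], and related functionals for GJMS operators of lower order are studied in [Lu]. These results concern regularized traces of the inverse operator. Here we treat the zeta function of $A$ on the whole half line where it converges. If $\lambda_j$ are the positive eigenvalues of $A_g$ and $\phi_j$ are orthonormal eigenfunctions, set
\[
\trace A_g^{-s}=\sum_j\lambda_j^{-s},\qquad
\zeta_s(x)=\sum_j\lambda_j^{-s}\phi_j(x)^2\qquad(s>1).
\]
Call a non-zero function $\Phi$ \emph{admissible} if it is a finite sum
\[
\Phi(t)=c_0t+\sum_i c_it^{s_i},\qquad c_0\ge0,\quad c_i>0,\quad s_i>1,
\]
and define $\trace\Phi(A_g^{-1})$ term by term. The round values are denoted by
\[
\Lambda_s=\trace\square_0^{-s}\quad(s\ge1),\qquad \Lambda_\Phi=\trace\Phi(\square_0^{-1}).
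\]

\begin{stmt}{Theorem 1}
For every admissible $\Phi$,
\[
\inf_{g\in\Gamma}\trace\Phi(A_g^{-1})\ \le\ \Lambda_\Phi. \tag{1.1}
\]
If the inequality is strict and $c_0>0$, the infimum is attained by a metric $g\in\Gamma$ for which $c_0m_g+\sum_i c_is_i\zeta_{s_i}$ is constant.
\end{stmt}

\noindent\textbf{Remarks.} 1. Okikiolu's theorem is the case $\Phi(t)=t$.

\noindent 2. Volume one is only a normalization. A change of volume rescales the coefficients of $\Phi$ and adds the same constant to both sides of (1.1).
\medskip

To include $c_0=0$, and so the pure powers, we let measures play the part of volume elements, as Kokarev [K] did for eigenvalues of surfaces. The space $\cH=H^{n/2}(M)/\R$ has the conformally invariant inner product $\langle u,w\rangle=\int uAw\,dV$. A \emph{generalized metric} is a probability measure $\nu$ on $M$, other than a point mass, such that
\[
\Var_\nu(u):=\int\Big(u-\int u\,d\nu\Big)^2d\nu\ \le\ C\langle u,u\rangle\qquad(u\in C^\infty(M)).
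\]
The map $u\mapsto u-\int u\,d\nu$ then extends to a bounded operator $J$ from $\cH$ to the space $L^2_0(\nu)$ of functions of mean zero. Put
\[
Q_\nu=J^*J,\qquad T_\nu=JJ^*,\qquad Z_s(\nu)=\trace Q_\nu^s=\trace T_\nu^s\in(0,\infty]\quad(s>1).
\]
If $\nu$ is the volume element of $g'\in\Gamma$, then $T_\nu=A_{g'}^{-1}$. Whenever $Z_s(\nu)<\infty$, we define $\zeta_s\in L^1(\nu)$ as before, using the eigenvalues $\lambda_j^{-1}$ and eigenfunctions of $T_\nu$. For $s=1$ we use the following formulas; see [Mor1] and [Ok1, (1.5), Lemma 2.1].

\begin{stmt}{Conformal change of the mass and the trace}
If $F^{2/n}g\in\Gamma$, its Robin mass differs by a constant from $m_g+\frac2{\gamma_n}\log F-2A^{-1}F$, and its regularized trace equals
\[
Z_1(F\,dV):=\int m_gF\,dV+\frac2{\gamma_n}\int F\log F\,dV-\int FA^{-1}F\,dV. \tag{1.2}
\]
\end{stmt}

We use (1.2) for all densities $F\in L\log L$, and set $Z_1=+\infty$ on other measures. Let $Z_\Phi=c_0Z_1+\sum c_iZ_{s_i}$, the first term being omitted if $c_0=0$.

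\begin{stmt}{Theorem $1'$}
Let $\Phi$ be admissible. The infimum of $Z_\Phi$ over generalized metrics equals the left side of $(1.1)$, and is at most $\Lambda_\Phi$. If it is less than $\Lambda_\Phi$, every minimizing sequence has a subsequence converging weakly to a minimizing generalized metric $\nu$. If $c_0>0$, then $\nu$ is the volume element of a metric as in Theorem 1. If $c_0=0$, then $\sum c_is_i\zeta_{s_i}$ is constant $\nu$-almost everywhere.
\end{stmt}

As in [Ok1], a sequence which concentrates at a point can be moved to the sphere. One must then know that no conformal metric on the sphere does better than the round one. For $s=1$ this is the logarithmic HLS inequality. For $s>1$ it is the main point of this paper.

\begin{stmt}{Theorem 2}
Let $n\ge1$ and $s>1$. For the operator $\square_0$, every generalized metric on $S^n$ satisfies
\[
Z_s(\nu)\ \ge\ \Lambda_s ,
\]
with equality exactly when $\nu$ is the image of $\sigma$ under a conformal transformation.
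\end{stmt}

Extremal problems for zeta functions and heat traces on spheres go back to Morpurgo [Mor1], [Mor2], [Mor3]; the paper [Mor2] contains local results on $S^2$. For $n=1$ the inequality follows from the bounds of [HPS] for sums of reciprocal Steklov eigenvalues. Letting $s\to\infty$ gives Hersch's bound for $\lambda_1$ [H]; for the associated existence theory on surfaces see [P].

The case $s\ge2$ of Theorem 2 takes only a few lines. The substance is the range $1<s<2$, which degenerates to the logarithmic HLS inequality as $s\to1$. There we place the center of mass of a minimizer at the origin and test the second variation on the coordinate functions. This idea is taken from Chang and Yang [CY] and Frank and Lieb [FL]. In our problem the second variation involves the entire spectrum of the unknown minimizer. The new step is to estimate it by the convexity remainder of the zeta function itself.

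The next result gives one condition which makes (1.1) strict for all $\Phi$ at once. It is in the spirit of the criterion of [DJLW] on surfaces.

\begin{stmt}{Theorem 3}
Let $n\ge3$. Suppose that in some coordinates centered at a point of $M$ the metric $g$ is conformally Euclidean, that $H(x,y)=G(x,y)+\frac{2n}{\gamma_n}\log|x-y|$ is smooth near $(0,0)$, and that
\[
b:=\sum_{i=1}^n\partial_{x_i}\partial_{y_i}H(0,0)<0 .
\]
Then $(1.1)$ is strict for every admissible $\Phi$. This applies to the operator induced by $\square$ on $\R P^n$.
\end{stmt}

Finally, the restriction $c_0>0$ in Theorem 1 is necessary.

\begin{stmt}{Theorem 4}
For each $n\ge1$ and $s>1$ there is an operator of type $\Delta^{n/2}$ on $S^n$, differing from $\square_0$ by an operator of finite rank, for which $(1.1)$ with $\Phi(t)=t^s$ is strict but the infimum is not attained on $\Gamma$.
\end{stmt}

\noindent\textbf{Remarks.} 1. Strictness cannot be dropped from Theorem $1'$. Let $A^{-1}$ be $\square_0^{-1}$ plus the projection onto the harmonics of degree one. Then every $Z_s(\nu)$ is strictly larger than it is for $\square_0$, so the infimum is $\Lambda_\Phi$ and is not attained.

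\noindent 2. We do not treat the continuation to $s<1$. Nor do we settle whether, for $n\ge3$, Theorem 2 holds with $t^s$ replaced by a general convex increasing function.

\bigskip
\head{Section 2. Proofs of the Theorems.}
\medskip

We always write $\ep=s-1$. The inner products of $\cH$ and $L^2(\nu)$ are $\langle\cdot,\cdot\rangle$ and $(\cdot,\cdot)$, and $\|\cdot\|_s$ is the norm of the Schatten class $\mathcal S_s$. Recall that for $s>1$ the function $X\mapsto\trace|X|^s$ is convex and continuously differentiable on the self-adjoint part of $\mathcal S_s$, with gradient $sX^{\ep}$ at $X\ge0$; see [Mc]. If $Z_s(\nu)<\infty$, we let $e_j$ be a complete orthonormal system in $\cH$ with $Q_\nu e_j=\mu_je_j$, $\mu_j\ge0$. Then
\[
\zeta_s=\sum_j\mu_j^{\ep}\,(Je_j)^2. \tag{2.1}
\]
Lemmas 2.1--2.4 and Proposition 2.6 below are proved in Section 3.

\begin{stmt}{Lemma 2.1}
Let $s>1$, and let $\nu$ and $\nu_k$ be generalized metrics.

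\noindent{\rm(a)} The functional $u\mapsto\int u\,d\nu$ is bounded on $H^{n/2}(M)$, and $\nu$ has no atoms.

\noindent{\rm(b)} A probability measure $\nu'\le C\nu$ is a generalized metric, and $Q_{\nu'}\le CQ_\nu$.

\noindent{\rm(c)} If $Z_s(\nu_k)$ is bounded and $\nu_k$ tends weakly to a measure $\nu'$ which is not a point mass, then $\nu'$ is a generalized metric and $Z_s(\nu')\le\liminf Z_s(\nu_k)$.

\noindent{\rm(d)} If $Z_\Phi(\nu)<\infty$, there are $g_k\in\Gamma$ with $\trace\Phi(A_{g_k}^{-1})\to Z_\Phi(\nu)$.
\end{stmt}

For $1<s<2$ and $z>0$ put
\[
f_z(t)=\frac{zt}{1+zt},\qquad d\kappa(z)=\frac{\sin\pi\ep}{\pi}\,z^{-s-1}\,dz .
\]

\begin{stmt}{Lemma 2.2}
Let $\beta(t,a)=t^s-a^s-sa^{\ep}(t-a)$ for $t\ge0$, $a>0$. If $s\ge2$, then $\beta(t,1)\ge\ep(t-1)^2$. If $1<s<2$, then
\[
\int f_z(t)f_z(a)\,d\kappa=ta\,\frac{t^\ep-a^\ep}{t-a},\qquad \int f_z(t)^2\,d\kappa=\ep t^s, \tag{2.2}
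\]
\[
\int\big(f_z(t)-f_z(a)\big)^2d\kappa\ \le\ \beta(t,a). \tag{2.3}
\]
\end{stmt}

\begin{stmt}{Lemma 2.3}
Let $Z_s(\nu)<\infty$ and $T=T_\nu$. Let $h\in L^2_0(\nu)$ be bounded, and let $\xi$ be the compression to $L_0^2(\nu)$ of multiplication by $h$. Then $\tau\mapsto Z_s((1+\tau h)\nu)$ has derivative $s\int h\zeta_s\,d\nu$ at $0$. If $1<s<2$ and this function has a local minimum at $0$, then
\[
\int\trace\big(f_z(T)\xi\big)^2\,d\kappa\ \ge\ 2\,(h,T^sh).
\]
\end{stmt}

\head{Proof of Theorem 2.}
Multiplying the operator by a constant, we take $\cH$ to be the functions of $\sigma$-mean zero, with $\langle u,w\rangle=\frac1{n!}\int u\,\square w\,d\sigma$. This form is invariant under conformal transformations, and hence so is $Z_s$.

Call $\nu$ \emph{balanced} if $\int x\,d\nu=0$. By Hersch's lemma ([H]; for measures see [La]), every probability measure without atoms has a balanced conformal image. The balanced probability measures form a weakly compact set containing no point mass. By Lemma 2.1(a),(c), some balanced $\nu$ therefore minimizes $Z_s$ among all generalized metrics. It suffices to show that every such $\nu$ equals $\sigma$. Write $Q=Q_\nu$, $T=T_\nu$, and define $v\in\cH$ by
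\[
\langle v,u\rangle=\int u\,d\nu .
\]
We must prove that $v=0$.

\smallskip\noindent\emph{Step 1. Spherical harmonics.}
Let $\Pi_l$ be the projection onto the harmonics of degree $l\ge1$, and $d_l$ its rank. Then $\Pi_1v=0$, and $Q_\sigma=\sum a_l\Pi_l$, where
\[
a_1=1,\qquad a_{l+1}=\frac{l}{l+n}\,a_l,\qquad d_la_l=\frac nl+\frac n{l+n-1}.
\]
Sums over $i$ run over the $n+1$ coordinate functions $x_i$, which satisfy $\langle x_i,x_j\rangle=\delta_{ij}/(n+1)$. Define bounded operators on $\cH$ by $X_iu=x_iu-\int x_iu\,d\sigma$. Since $|x|=1$,
\[
\sum_iX_ix_i=0. \tag{2.4}
\]
The Gegenbauer polynomials, normalized by $P_l(1)=1$, satisfy $tP_l=\alpha_lP_{l+1}+(1-\alpha_l)P_{l-1}$ with $\alpha_l=\frac{l+n-1}{2l+n-1}$. Multiplying a zonal kernel by $x\cdot y$ therefore gives
\[
\sum_iX_i\Big(\sum_l b_l\Pi_l\Big)X_i=\sum_l\big(\alpha_lb_{l+1}+(1-\alpha_l)b_{l-1}\big)\Pi_l,\qquad b_0:=0. \tag{2.5}
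\]
Also
\[
d_l\alpha_l=d_{l+1}(1-\alpha_{l+1})=a_{l+1}^{-1}-a_l^{-1}. \tag{2.6}
\]
The adjoint of $X_i$ in $\cH$ is $Q_\sigma X_iQ_\sigma^{-1}$. So (2.5) gives $\sum_iX_iX_i^*=\sum_l\rho_l\Pi_l$, with
\[
\rho_1=\frac n{(n+1)^2},\qquad
1<\rho_l=1+\frac n{(l-1)(l+n)}\le\rho_2=2-\frac2{n+2}\quad(l\ge2). \tag{2.7}
\]
As $\nu$ is balanced, $\langle Qx_i,u\rangle=\int x_iu\,d\nu=\langle x_i,u\rangle+\langle v,X_iu\rangle$. Thus $Qx_i=x_i+X_i^*v$, and by (2.4) and (2.7),
\[
\sum_i\|(Q-1)x_i\|^2\ge\|v\|^2,\qquad \sum_i\|Qx_i\|^2\ge1+\|v\|^2. \tag{2.8}
\]

\smallskip\noindent\emph{Step 2. The convexity remainder.}
Put $w_{lj}=\|\Pi_le_j\|^2$. The squares of an $\cH$-orthonormal basis of the harmonics of degree $l$ add up to the constant $d_la_l$. Hence
\[
\sum_lw_{lj}=1,\qquad\sum_jw_{lj}=d_l,\qquad
\sum_jw_{lj}\mu_j=\trace\Pi_lQ=d_la_l-\|\Pi_lv\|^2. \tag{2.9}
\]
Since $Z_s(\nu)\le Z_s(\sigma)$, $\Pi_1v=0$ and $a_2=1/(n+1)$, it follows that
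\[
\mathcal B:=\sum_{l,j}w_{lj}\,\beta(\mu_j,a_l)
=Z_s(\nu)-Z_s(\sigma)+s\sum_la_l^\ep\|\Pi_lv\|^2
\ \le\ \frac{s\,\|v\|^2}{(n+1)^{\ep}}. \tag{2.10}
\]
All terms of $\mathcal B$ are non-negative. If $s\ge2$, keep those with $l=1$. By Lemma 2.2 and (2.8),
\[
\mathcal B\ge\ep\,\|(Q-1)\Pi_1\|_2^2\ge\ep(n+1)\|v\|^2\ge s\|v\|^2,
\]
and (2.10) forces $v=0$. From now on $1<s<2$.

\smallskip\noindent\emph{Step 3. The second variation.}
Let $\xi_i$ be the compression of $x_i$ to $L^2_0(\nu)$, and set
\[
I=\sum_i\int\trace\big(f_z(T)\xi_i\big)^2d\kappa .
\]
We have $\sum_i(x_i,x_i)=1$ and $(x_i,Tx_i)=\|Qx_i\|^2$. Lemma 2.3, Jensen's inequality and (2.8) give
\[
I\ \ge\ 2\sum_i(x_i,T^sx_i)\ \ge\ 2\big(1+\|v\|^2\big)^s\ \ge\ 2+2s\|v\|^2. \tag{2.11}
\]

We first deduce a rough bound for $v$. Since $\trace(f_z(T)\xi_i)^2\le\trace f_z(T)^2\xi_i^2$ and $\sum\xi_i^2\le1$, formula (2.2) gives $I\le\ep Z_s(\nu)\le\ep Z_s(\sigma)$. By Bernoulli's inequality $\frac{\ep n}{l+n}a_l^\ep\le a_l^\ep-a_{l+1}^\ep$. With $h_n=1+\frac12+\dots+\frac1n$ we get
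\[
\ep Z_s(\sigma)=\ep\sum_l\Big(\frac nl+\frac n{l+n-1}\Big)a_l^\ep
\le2+\ep\sum_l\Big(\frac nl+\frac n{l+n-1}-\frac{2n}{l+n}\Big)=2+\ep(nh_n+1).
\]
Comparison with (2.11) yields
\[
\omega:=\frac{\|v\|^2}{n+1}\ \le\ \frac{\ep h_n}2. \tag{2.12}
\]

\smallskip\noindent\emph{Step 4. An upper bound for $I$ which is exact at $\sigma$.}
Define $Y_iu=X_iu-\langle v,u\rangle x_i$, so that $\xi_iJ=JY_i$. Put
\[
S=f_z(Q),\qquad S_0=f_z(Q_\sigma),\qquad D=S-S_0,\qquad \widetilde S=\sum_iX_iS_0X_i .
\]
These are Hilbert--Schmidt operators. From $f_z(T)=zJ(1+zQ)^{-1}J^*$ and $J^*\xi_iJ=QY_i$ we get $\trace(f_z(T)\xi_i)^2=\trace(SY_i)^2$. Now $S_0x_i=f_z(1)x_i$ and $\langle v,x_i\rangle=0$, so (2.4) shows that
\[
\sum_iY_iS_0Y_i\,u=\widetilde Su-\sum_i\langle X_i^*S_0v,u\rangle x_i,
\qquad \sum_i\langle X_i^*S_0v,S_0x_i\rangle=0 .
\]
Expanding $S=S_0+D$, we obtain
\[
\sum_i\trace(SY_i)^2=\trace S_0\widetilde S+2\trace D\widetilde S
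-2\sum_i\langle X_i^*S_0v,Dx_i\rangle+\sum_i\trace(DY_i)^2. \tag{2.13}
\]
We integrate the four terms against $d\kappa$. Note first that by (2.3),
\[
\int\|D\|_2^2\,d\kappa=\sum_{l,j}w_{lj}\int\big(f_z(\mu_j)-f_z(a_l)\big)^2d\kappa\ \le\ \mathcal B. \tag{2.14}
\]

By (2.5), (2.6) and (2.2), the first term contributes
\[
2\sum_ld_l\alpha_l\int f_z(a_l)f_z(a_{l+1})\,d\kappa=2\sum_l\big(a_l^\ep-a_{l+1}^\ep\big)=2 .
\]

The second term is non-positive. Indeed $\widetilde S$ is a combination of the $\Pi_l$ with non-negative coefficients, and $\trace\Pi_lD\le0$ by (2.9), because $f_z$ is concave and increasing.

For the third term, (2.7) and (2.2) give $\int\sum_i\|X_i^*S_0v\|^2d\kappa\le\rho_2\,\ep\,(n+1)^{-s}\|v\|^2$. Moreover $\sum_i\|Dx_i\|^2\le\|D\|_2^2/(n+1)$. By the Cauchy--Schwarz inequality, (2.14) and (2.10), this term contributes at most
\[
\frac{2\sqrt{\rho_2\ep s}}{(n+1)^{s}}\,\|v\|^2
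\le\frac{s\|v\|^2}{(n+1)^\ep}\cdot2\sqrt{\frac2{n+2}\cdot\frac{\ep}{n+1}}
\le\frac{s\|v\|^2}{(n+1)^\ep}\Big(\frac2{n+2}+\frac\ep{n+1}\Big).
\]

The fourth term is at most $\sum_i\|DY_i\|_2^2\le\|\sum_iY_iY_i^*\|\,\|D\|_2^2$. Let $\|u\|=1$ and $\theta=\|\Pi_1u\|^2$. Since $Y_i^*u=X_i^*u-\langle x_i,u\rangle v$, the triangle and Cauchy--Schwarz inequalities give
\[
\sum_i\|Y_i^*u\|^2\le\Big(\sqrt{\rho_2-(\rho_2-\rho_1)\theta}+\sqrt{\omega\theta}\Big)^2
\le\rho_2\Big(1+\frac{\omega}{\rho_2-\rho_1}\Big)\le\rho_2+\frac54\,\omega ,
\]
where we used $\rho_1\le\frac14$ and $\rho_2\ge\frac43$. By (2.12), (2.14) and (2.10), this term contributes at most
\[
\frac{s\|v\|^2}{(n+1)^\ep}\Big(2-\frac2{n+2}+\frac58\,\ep h_n\Big).
\]

\smallskip\noindent\emph{Step 5. Conclusion.}
Add the four contributions, use $\frac1{n+1}\le\frac12h_n$, and compare with (2.11):
\[
2s\|v\|^2\ \le\ I-2\ \le\ \frac{s\|v\|^2}{(n+1)^\ep}\Big(2+\frac98\,\ep h_n\Big).
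\]
On the other hand $\log(1+1/j)\ge(\log2)/j$ for $j\ge1$, so
\[
2(n+1)^\ep\ \ge\ 2+2\ep\log(n+1)\ \ge\ 2+(2\log2)\,\ep h_n\ >\ 2+\frac98\,\ep h_n .
\]
Hence $v=0$. \qed

\head{Proof of Theorems 1 and $1'$.}
We return to the original normalization. The following facts about $Z_1$ are proved in [Ok1].
\begin{itemize}
\item[(O1)] $Z_1$ is continuous on the probability densities in $L\log L$, and is bounded below (Lemma 2.2 and Proposition 2.9 there).
\item[(O2)] If $F_k\,dV$ tends weakly to a point mass, then $\liminf Z_1(F_k\,dV)\ge\Lambda_1$ (Propositions 2.6 and 2.12 there).
\item[(O3)] If $F\,dV$ gives measure at most $1-\delta$ to every ball of radius $\delta$, then $Z_1(F\,dV)\ge\frac{2\delta}{\gamma_n}\int F\log F\,dV-C_\delta$ (Proposition 2.13 there).
\end{itemize}
To treat $s>1$ we compare all the eigenvalues on $M$ and on the sphere at once. A superscript $S$ indicates a quantity computed for $\square_0$.

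\begin{stmt}{Lemma 2.4}
Let $\psi$ be a diffeomorphism from a neighborhood of $p\in M$ onto an open subset of the round sphere of volume one, with $d\psi_p$ an isometry. For each $\eta>0$ there is a ball $U$ about $p$ with the following property. A probability measure $\nu$ carried by $U$ is a generalized metric if and only if $\psi_*\nu$ is, and in that case
\[
e^{-s\eta}Z_s^S(\psi_*\nu)\le Z_s(\nu)\le e^{s\eta}Z_s^S(\psi_*\nu)\quad(s>1),\qquad
Z_1^S(\psi_*\nu)-\eta\le Z_1(\nu)\le Z_1^S(\psi_*\nu)+\eta .
\]
\end{stmt}

\begin{stmt}{Proposition 2.5}
Let $p\in M$. Every sequence of generalized metrics $\nu_k$ tending weakly to $\delta_p$ satisfies $\liminf Z_s(\nu_k)\ge\Lambda_s$ for all $s\ge1$. There is such a sequence with $Z_s(\nu_k)\to\Lambda_s$ for all $s\ge1$.
\end{stmt}

For $s=1$ the first assertion is (O2). For $s>1$, let $\nu_k'$ be the normalized restriction of $\nu_k$ to the ball $U$ of Lemma 2.4. By Lemma 2.1(b) and Theorem 2,
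\[
Z_s(\nu_k)\ge\nu_k(U)^sZ_s(\nu_k')\ge\nu_k(U)^se^{-s\eta}\Lambda_s .
\]
Let $k\to\infty$ and then $\eta\to0$. For the second assertion, let $\sigma_\theta$ be the normalized restriction of $\sigma$ to the complement of a cap of measure $\theta$. Lemma 2.1(b) and (1.2) give
\[
Z_s^S(\sigma_\theta)\le\Lambda_s+O(\theta)\qquad(s\ge1). \tag{2.15}
\]
Conformal transformations preserve each $Z_s^S$, and a suitable one carries the support of $\sigma_\theta$ into any given neighborhood of $\psi(p)$. Transfer the resulting measure to $M$ by Lemma 2.4, and let $\theta$, $\eta$ and the radius of the neighborhood tend to zero. This proves Proposition 2.5.

Together with Lemma 2.1(d), the proposition gives (1.1) and the equality of the two infima. Suppose (1.1) is strict. Take a minimizing sequence and pass to a subsequence with a weak limit $\nu$. Each term of $Z_\Phi(\nu_k)$ is bounded below, hence also above. By Proposition 2.5, $\nu$ is not a point mass. If $c_0=0$, then $\nu$ is a minimizer by Lemma 2.1(c), and Lemma 2.3 shows that $\sum c_is_i\zeta_{s_i}$ is constant $\nu$-almost everywhere.

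Let $c_0>0$ and write $\nu_k=F_k\,dV$. The support of $\nu$ contains two points, so (O3) applies for large $k$ with a fixed $\delta$. Thus the entropies are bounded and the $F_k$ are uniformly integrable. So $\nu=F\,dV$, and $\int F\log F\le\liminf\int F_k\log F_k$ by convexity. The inequality $ab\le a\log^+a+e^b$ gives, for $0<r<1$,
\[
\int_{B(x,r)}F_k(y)\log\frac1{d_g(x,y)}\,dV(y)\ \le\ 2\int_{B(x,r)}F_k\log^+F_k\,dV+Cr^{1/2}, \tag{2.16}
\]
and the same holds for $F$. Integrating against $\nu_k$, we see that the pairs with $d_g(x,y)<r$ contribute at most $C\sup_y\nu_k(B(y,r))+Cr^{1/2}$ to $\iint|G|\,d\nu_k\,d\nu_k$. This tends to zero with $r$, uniformly in $k$. Hence the last term of (1.2) converges, and $Z_1(\nu)\le\liminf Z_1(\nu_k)$.

By (2.16), $\int|G(x,y)|\,d\nu(y)$ is bounded, so $\nu$ is a generalized metric by Schur's test. Lemma 2.1(c) now shows that it is a minimizer. The next proposition completes the proof. \qed

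\begin{stmt}{Proposition 2.6}
If $c_0>0$, every generalized metric minimizing $Z_\Phi$ is the volume element of a metric $g'\in\Gamma$ for which $c_0m_{g'}+\sum c_is_i\zeta_{s_i}$ is constant.
\end{stmt}

\head{Proof of Theorem 3.}
By stereographic projection, regard the coordinate patch also as a part of the sphere. For the sphere the function $H$ has the form $a(x)+a(y)$. Let $\nu$ be the probability measure proportional to $(\eta^2+|x|^2)^{-n}dx$ on $\{|x|<\eta^{1/4}\}$. It is a conformal image of $\sigma_\theta$ with $\theta=O(\eta^{3n/4})$. Since $n\ge3$, (2.15) gives $Z_s^S(\nu)\le\Lambda_s+o(\eta^2)$ as $\eta\to0$, and $(x_1,x_1)$ is comparable to $\eta^2$. By (1.2) and Taylor's formula,
\[
Z_1(\nu)-Z_1^S(\nu)=\int H(x,x)\,d\nu-\iint H\,d\nu\,d\nu=b\,(x_1,x_1)+o(\eta^2).
\]

Let $T$ and $T'$ be the operators on $L^2_0(\nu)$ belonging to $M$ and to the sphere. Their difference $K$ is the compression of the operator with kernel
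\[
H(x,y)-H(x,0)-H(0,y)+H(0,0).
\]
This kernel is $\sum b_{ij}x_iy_j$, where $\sum b_{ii}=b$, plus smooth multiples of the monomials $x_ix_ky_j$ and $x_iy_jy_k$. Expanding the smooth factors in absolutely convergent Fourier series shows that the latter terms have trace norm $O(\eta^{9/4})$. In particular $\|K\|_1=O(\eta^2)$. As $T'$ is uniformly bounded, $\|T^\ep-T'^\ep\|\to0$. For $s>1$, convexity and rotational symmetry now give
\[
Z_s(\nu)-Z_s^S(\nu)\le s\trace T^\ep K=s\,b\,(x_1,T'^\ep x_1)+o(\eta^2).
\]
On the sphere the norm of $u=\eta x_1/(\eta^2+|x|^2)$ does not depend on $\eta$, so $(x_1,T'x_1)\ge(x_1,u)^2/\|u\|^2\ge c\eta^2$. It follows that $(x_1,T'^\ep x_1)\ge c'\eta^2$: use boundedness of $T'$ if $\ep\le1$, and Jensen's inequality if $\ep\ge1$. Thus $Z_\Phi(\nu)<\Lambda_\Phi$ for small $\eta$.

On $\R P^n$, if $X(x)$ denotes inverse stereographic projection, then
\[
H(x,y)=a(x)+a(y)-\frac n{\gamma_n}\log\big(2+2X(x)\cdot X(y)\big).
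\]
Hence $b=-\frac n{2\gamma_n}\sum_i|\partial_iX(0)|^2<0$. \qed

\head{Proof of Theorem 4.}
We divide both operators by $\gamma_n$, so that $\square_0^{-1}=\sum a_l\Pi_l$ as in the proof of Theorem 2, and we put $\Lambda=Z_s^S(\sigma)^{1/s}$. For a large integer $L$ and a small $c>0$, define
\[
A^{-1}=cL^2\,\Pi_1+G_L,\qquad G_L=\sum_l\min(a_l,a_L)\,\Pi_l .
\]
Then $\trace G_L^s\le CL^{-n\ep}$. Set
\[
W(\nu)=\sum_i\Var_\nu(x_i)=\iint(1-x\cdot y)\,d\nu\,d\nu .
\]
The kernel $d_lP_l(x\cdot y)$ of $\Pi_l$ defines a non-negative operator on $L^2_0(\nu)$. Since $|P_l'|\le P_l'(1)=l(l+n-1)/n$ on $[-1,1]$, the trace of this operator is
\[
d_l\iint\big(1-P_l(x\cdot y)\big)\,d\nu\,d\nu\ \le\ \frac{2l+n-1}{a_l}\,W(\nu). \tag{2.17}
\]

First let $\nu$ be uniform on a cap $U$ of radius $R/L$. The part of $T_\nu$ coming from $G_L$ is a compression of $\sigma(U)^{-1}1_UG_L1_U$. By Jensen's inequality,
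\[
\trace(1_UG_L1_U)^s\le\trace 1_UG_L^s1_U=\sigma(U)\trace G_L^s .
\]
With (2.17) this gives $Z_s(\nu)^{1/s}\le CR^{-n\ep/s}+CcR^2$. Fix $R$ large and then $c$ small. For all large $L$ we obtain
\[
\inf Z_s^{1/s}\le\Lambda/2, \tag{2.18}
\]
so (1.1) is strict.

Suppose that for a sequence $L\to\infty$ there is a minimizer $\nu$ with smooth positive density. By Lemma 2.3, $\zeta_s$ is the constant $Z_s(\nu)\le\Lambda^s$. Let $\tau=cL^2+a_L$, and let $Y$ be a harmonic of degree one with $\int Y^2d\sigma=1$. Then $u=\sqrt\tau\,Y$ is a unit vector in the space $\cH$ defined by $A$. By (2.1) and Bessel's inequality,
\[
\Lambda^s\ge\int\zeta_s\,d\sigma\ge\sum_j\mu_j^\ep\Big(\int Ye_j\,d\sigma\Big)^2=\tau\,\langle u,Q_\nu^\ep u\rangle .
\]
So $\langle u,Q_\nu^\ep u\rangle\to0$. Since $\|Q_\nu\|\le\Lambda$, also $\tau\Var_\nu(Y)=\langle u,Q_\nu u\rangle\to0$. Therefore $L^2W(\nu)\to0$. But $\square_0^{-1}\le A^{-1}+\sum_{l\le L}a_l\Pi_l$. Hence Theorem 2, (2.17) and (2.18) give
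\[
\Lambda\le Z_s^S(\nu)^{1/s}\le Z_s(\nu)^{1/s}+L(L+n)\,W(\nu)\le\Lambda/2+o(1),
\]
a contradiction. \qed

\bigskip
\head{Section 3. Proofs of the auxiliary results.}
\medskip

Choose $N$ vector fields which span every tangent space of $M$, and compose their flows. This gives a smooth family of diffeomorphisms $\varphi_h$, $h\in\R^N$, with $\varphi_0$ the identity, such that each map $h\mapsto\varphi_h(x)$ is a submersion near $0$.

\head{Proof of Lemma 2.1.}
(a) Otherwise there are smooth $u_k\to0$ in $H^{n/2}$ with $\int u_k\,d\nu=1$. As $\Var_\nu(u_k)\to0$, we have $u_k\to1$ in $L^2(\nu)$. Then $\Var_\nu(\chi)=\lim\Var_\nu(\chi u_k)=0$ for every smooth $\chi$, so $\nu$ is a point mass, which is excluded. Thus $H^{n/2}$ maps boundedly into $L^2(\nu)$. Point evaluations are unbounded on $H^{n/2}$, so there are no atoms.

(b) Use $\Var_\nu(u)=\min_c\int(u-c)^2d\nu$ and (a).

(c) We have $Z_s(\nu)=\sup\sum_j\Var_\nu(u_j)^s$, the supremum being over finite orthonormal families of smooth elements of $\cH$. Each of these sums is weakly continuous in $\nu$.

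(d) Give $H^{n/2}=\cH\oplus\R$ the squared norm $\langle u,u\rangle+(\int u\,dV)^2$, and let the operator $N_\nu$ represent the form $\int u^2d\nu$. Then
\[
Q_\nu\oplus0=N_\nu-N_\nu1\otimes N_\nu1,
\]
so $N_\nu\in\mathcal S_{s_i}$ for each $i$. The measure $(\varphi_h)_*\nu$ corresponds to $U_h^*N_\nu U_h$, where $U_hu=u\circ\varphi_h$. As $h\to0$, both $U_h$ and $U_h^*$ tend strongly to the identity. Hence $U_h^*N_\nu U_h\to N_\nu$ in $\mathcal S_{s_i}$.

Average $(\varphi_h)_*\nu$ against a smooth approximate identity in $h$, multiply by $1-1/k$, and add $dV/k$. The resulting measures $\nu_k$ have smooth positive densities, and $Q_{\nu_k}\to Q_\nu$ in each $\mathcal S_{s_i}$. If $\nu$ has a density in $L\log L$, the densities also converge in $L\log L$, and (O1) applies. \qed

\head{Proof of Lemma 2.2.}
For $s\ge2$, Taylor's formula gives
\[
\beta(t,1)=s\ep(t-1)^2\int_0^1(1-\theta)(1-\theta+\theta t)^{s-2}d\theta\ \ge\ \ep(t-1)^2 .
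\]
For $1<s<2$, formulas (2.2) follow by partial fractions from
\[
t^\ep=\frac{\sin\pi\ep}\pi\int_0^\infty\frac{t}{1+zt}\,z^{-\ep}\,dz. \tag{3.1}
\]
In (2.3) we may take $a=1$, by homogeneity. By (2.2), the right side minus the left side equals $t\,q(t)/(t-1)$, where
\[
q(t)=(1-\ep)(t^s-1)+s(t^\ep-t).
\]
Now $q(1)=0$, and $q'(t)=s\big((1-\ep)t^\ep+\ep t^{\ep-1}-1\big)\ge0$ by the inequality of arithmetic and geometric means. \qed

\head{Proof of Lemma 2.3.}
With $P=\tau\xi-\tau^2h\otimes h$, the variance of $u$ for the measure $(1+\tau h)\nu$ is $(Ju,(1+P)Ju)$. So the function in question is $\trace T_\tau^s$, where $T_\tau=T^{1/2}(1+P)T^{1/2}$. Its derivative at $0$ is $s\trace T^s\xi=s\int h\zeta_s\,d\nu$.

Let $1<s<2$. From (3.1),
\[
t^s=s\int\big(zt-\log(1+zt)\big)\,d\kappa=\int\big(zt-f_z(t)\big)\,d\kappa .
\]
Suppose first that $T$ has finite rank, and put $K=f_z(T)^{1/2}Pf_z(T)^{1/2}$. Then $\det(1+zT_\tau)=\det(1+zT)\det(1+K)$, and therefore
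\[
\trace T_\tau^s-\trace T^s=s\trace T^sP+s\int\trace\big(K-\log(1+K)\big)\,d\kappa .
\]
Since $\|K\|\le\|P\|$ and $\|K\|_2\le\|P\|\,\|f_z(T)\|_2$, the last integrand equals
\[
\tfrac12\tau^2\trace(f_z(T)\xi)^2+O(|\tau|^3)\trace f_z(T)^2 .
\]
By (2.2), we conclude that
\[
\trace T_\tau^s=\trace T^s+s\tau\trace T^s\xi
+\frac{s\tau^2}2\Big(\int\trace(f_z(T)\xi)^2d\kappa-2(h,T^sh)\Big)+O(|\tau|^3)\trace T^s,
\]
with a constant depending only on $\sup|h|$. The formula extends to general $T$ by applying it to the spectral truncations of $T$. The lemma follows. \qed

\head{Proof of Lemma 2.4.}
For a distribution $f$ annihilating the constants, let $E(f)=\sup_u f(u)^2/\langle u,u\rangle$. This is the quadratic form of $A^{-1}$, and is comparable to $\|f\|^2_{H^{-n/2}}$. By duality, $J$ is bounded exactly when the form $h\mapsto E(h\nu)$ is bounded on $L^2_0(\nu)$, and then $E(h\nu)=(h,T_\nu h)$. By the min-max principle, the assertions for $s>1$ follow once we show that
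\[
|E(f)-E^S(\psi_*f)|\le o(1)\,\|f\|^2_{H^{-n/2}} \tag{3.2}
\]
uniformly as the support of $f$ shrinks to $p$.

Near $p$, the difference in (3.2) is the quadratic form of a classical pseudodifferential operator of order $-n$ whose principal symbol vanishes over $p$. Given $\delta>0$, multiply this operator on both sides by a cutoff equal to one near $p$, chosen so that the principal symbol has modulus at most $\delta|\xi|^{-n}$. For $f$ supported where the cutoff equals one, G\aa rding's inequality bounds the difference by
\[
2\delta\|f\|_{H^{-n/2}}^2+C_\delta\|f\|^2_{H^{-(n+1)/2}} .
\]
No non-zero element of $H^{-n/2}$ is supported at a point. Hence a bounded sequence in $H^{-n/2}$ with supports shrinking to $p$ tends weakly to zero, and so tends to zero in $H^{-(n+1)/2}$. This proves (3.2).

For $s=1$ and $\nu=F\,dV$, formula (1.2) and the expansion of $G$ give
\[
Z_1(\nu)=\frac2{\gamma_n}\int F\log F\,dV+\frac{2n}{\gamma_n}\iint\log d_g(x,y)\,d\nu\,d\nu+o(1),
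\]
uniformly as $U$ shrinks. The same holds on the sphere, and on $U$ the map $\psi$ changes distances and volumes by factors $1+o(1)$. \qed

\head{Proof of Proposition 2.6.}
Let $\nu=F\,dV$ be a minimizer.

\smallskip\noindent\emph{The Euler--Lagrange equation.}
Replace $F$ by $(1-\tau)F+\tau$. The operator $Q_\nu$ changes by $O(\tau)$ in each $\mathcal S_{s_i}$, so all terms of $Z_\Phi$ other than the entropy change by $O(\tau)$. By convexity, the change in the entropy is at most $\operatorname{vol}\{F=0\}\,\tau\log\tau$. Hence $F>0$ almost everywhere. The variations of Lemma 2.3 now give
\[
c_0\Big(m_g+\frac2{\gamma_n}\log F-2A^{-1}F\Big)+\sum_ic_is_i\zeta_{s_i}=\text{constant} \tag{3.3}
\]
almost everywhere. By the formula for the conformal change of the mass, it remains only to show that $w=\log F$ is smooth. The function $A^{-1}F$ is bounded by (2.16), and $\zeta_{s_i}\ge0$. Thus $F$ is bounded above.

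\smallskip\noindent\emph{Continuity.}
Fix $s=s_i$. Let $H_0^r$ be the elements of $H^r(M)$ with integral zero, write $[\cdot,\cdot]$ for the pairing given by $dV$, and identify $\cH$ with $H_0^{n/2}$. Then $Q_\nu=A^{-1}B$, where $Bu=F\,(u-\int u\,d\nu)$. The operator $L=Q_\nu^\ep A^{-1}$ satisfies $[f,Lf]=\sum\mu_j^\ep[f,e_j]^2$. Suppose that $L$ is bounded from $H_0^{-r}$ to $H_0^r$ for some $r\in(n/2,n]$. Then by (2.1),
\[
\zeta_s(x)=[\delta_x-\nu,\,L(\delta_x-\nu)], \tag{3.4}
\]
and this function is H\"older continuous, because $x\mapsto\delta_x\in H^{-r}$ is.

Since $F$ is bounded, $Q_\nu\le CA^{-1}$ on $\cH$. With $\theta=\min(\ep,1)$, the L\"owner--Heinz inequality gives $Q_\nu^\ep\le CA^{-\theta}$. So we may take $r=n(1+\theta)/2$, and (3.3) shows that $w$ is continuous. In particular $F$ has a positive lower bound.

\smallskip\noindent\emph{Dependence of $L$ on $A$ and $B$.}
Let $(A,B)$ vary in a small complex neighborhood of the given pair in the Banach space
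\[
\big(\mathcal L(H_0^n,H_0^0)\cap\mathcal L(H_0^0,H_0^{-n})\big)\times\mathcal L(H_0^0).
\]
We claim that $L$ extends holomorphically to this neighborhood, with values in $\mathcal L(H_0^{-r},H_0^r)$ for some $r>n/2$. If $\ep<1$, then by (3.1),
\[
L=\frac{\sin\pi\ep}\pi\int_0^\infty L_z\,z^{-\ep}dz,\qquad
L_z=(A+zB)^{-1}BA^{-1}=z^{-1}\big(A^{-1}-(A+zB)^{-1}\big).
\]
The real parts of $A$ and $B$ are uniformly coercive on $H_0^{n/2}$ and $H_0^0$ respectively. So $(A+zB)^{-1}$ is $O(1)$ from $H_0^{-n/2}$ to $H_0^{n/2}$, and is $O((1+z)^{-1})$ on $H_0^0$. The identity $(A+zB)^{-1}=A^{-1}(1-zB(A+zB)^{-1})$ then shows that it is $O(1)$ from $H_0^0$ to $H_0^n$.

Thus $L_z$ is $O(1/z)$ from $H_0^{-n/2}$ to $H_0^{n/2}$, and $O(1)$ from $H_0^{-n}$ to $H_0^n$. By interpolation it is $O((1+z)^{-1+\ep/2})$ from $H_0^{-r}$ to $H_0^r$, where $r=n/2+n\ep/4$. The integral converges uniformly, which proves the claim for $\ep<1$. For $\ep\ge1$, multiply on the left by an integer power of $A^{-1}B$, which maps $H_0^0$ to $H_0^n$.

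\smallskip\noindent\emph{Smoothness.}
We use a version of Angenent's parameter trick [An]. Solve (3.3) for $\log F$, keeping the constant fixed. For $(h,w')$ near $(0,w)$ in $\R^N\times C(M)$, let $\mathcal N(h,w')$ be the resulting right side, computed with $g$ and $A$ pulled back by $\varphi_h$, and with $\nu$ replaced by the normalization of $e^{w'}\varphi_h^*dV$. Pulling back (3.3) gives
\[
w\circ\varphi_h=\mathcal N(h,w\circ\varphi_h).
\]
The pulled back quadratic forms are represented, with respect to the fixed measure $dV$, by a smooth family of pseudodifferential operators of order $n$. By the claim and (3.4), $\mathcal N$ is therefore a smooth map into a H\"older space. In particular $\partial_{w'}\mathcal N(0,w)$ is compact on $C(M)$.

Choose $\ell:C(M)\to\R^d$, given by integration against smooth functions, which is injective on the finite dimensional null space of $1-\partial_{w'}\mathcal N(0,w)$. The derivative at $(0,w)$ of
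\[
\Psi(h,w')=\big(h,\ w'-\mathcal N(h,w'),\ \ell(w')\big)
\]
is injective, with closed range of finite codimension. So $\Psi$ has a smooth local left inverse. Now $h\mapsto w\circ\varphi_h$ is continuous into $C(M)$, and $\Psi(h,w\circ\varphi_h)=(h,0,\ell(w\circ\varphi_h))$ is smooth in $h$, as a change of variables shows. Hence $h\mapsto w\circ\varphi_h$ is smooth near $0$. Since each map $h\mapsto\varphi_h(x)$ is a submersion, $w$ is smooth. \qed

\end{document}
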